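\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\hcr}{\mathbb H^5_\RR}
\newcommand{\htr}{\mathbb H^3_\RR}
\newcommand{\X}{\mathscr X}
\newcommand{\M}{\mathscr M}
\newcommand{\Ga}{\Gamma}
\newcommand{\bs}{\backslash}
\newcommand{\wS}{\widetilde\Sigma}
\newcommand{\nd}[1]{\underset{#1}{\bullet}}
\newcommand{\ed}[1]{\overset{#1}{\rule[.5ex]{2.2em}{.4pt}}}

\title{A closed hyperbolic $5$-manifold\\ and its fibrations over the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a closed real hyperbolic $5$-manifold which fibres
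smoothly over the circle, analogous to the examples of J{\o}rgensen in
dimension $3$. The fibred hyperbolic manifolds of finite volume
previously known in higher dimensions all have cusps. Ours is
arithmetic over $\QQ(\sqrt5)$, and is tiled by copies of a compact
Coxeter polytope with eight facets. We use a circle-valued function
whose critical set consists of totally geodesic $3$-manifolds and of
the vertices of a $12$-regular graph, and we remove this set by means
of a second cohomology class, built from two icosahedra.
\end{abstract}

\section{Introduction}
\label{sec:intro}

In \cite{Jor}, J{\o}rgensen found closed hyperbolic $3$-manifolds
which fibre over the circle. The group of a fibre is then a closed
surface group, acting on $\htr$ without parabolic elements, whose
limit set is the whole sphere at infinity. Thurston asked whether this
is the rule up to finite covers, and Agol \cite{Ago08,Ago13}, building
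on work of Wise, proved that it is. The Euler characteristic forbids
such fibrations in even dimensions. They are conjectured to exist
virtually in all odd dimensions, see \cite[\S 4]{Kie}.

Italiano, Martelli and Migliorini \cite{IMM} gave the first examples
beyond dimension $3$, in dimension $5$ (see also the survey
\cite{Sto}), and Guo \cite{Guo} has recently given examples in
dimension $7$. All of them have cusps. They are obtained from
right-angled polytopes, which cannot be compact in dimension at least
$5$, see \cite{PV}. For closed manifolds, the closest results we know
are the circle-valued Morse functions with the least possible number
of critical points of Battista and Martelli \cite{BM} in dimension
$4$, and the work of Chen \cite[Rem.~1.4]{Che}. The latter gives, for
odd-dimensional hyperbolic manifolds with virtually RFRS fundamental
group, virtual morphisms onto $\ZZ$ whose kernel has type FP over
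every field, but it leaves open even the finite presentability of the
kernel. To our knowledge, no closed hyperbolic manifold of dimension
greater than $3$ was known to fibre over the circle.

In this paper, we construct one in dimension $5$.

Let $\tau=\frac{1+\sqrt5}{2}$, and let $\hcr$ be the real hyperbolic
$5$-space defined by the quadratic form
$$
q=-\tau z_0^2+z_1^2+z_2^2+z_3^2+z_4^2+z_5^2\;.
$$
The group $\operatorname{O}^+(q,\ZZ[\tau])$ of the automorphs of $q$
over $\ZZ[\tau]$ which preserve $\hcr$ is a cocompact arithmetic
lattice, studied by Bugaenko \cite{Bug}.

\begin{theo}\label{theo:intro}
There exists a closed orientable real hyperbolic $5$-manifold which is
the total space of a smooth fibre bundle over the circle. More
precisely, every lattice commensurable with
$\operatorname{O}^+(q,\ZZ[\tau])$ has a torsion-free subgroup $\Ga$ of
finite index such that $\Ga\bs\hcr$ is such a manifold.
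\end{theo}

A nonhyperbolic subgroup of a hyperbolic group with a finite
classifying space was obtained in \cite{IMM} by filling the cusps. The
same argument now gives an example where the subgroup is the group of
a closed manifold and the ambient group is a lattice.

\begin{coro}\label{coro:intro}
There exists a closed aspherical smooth $4$-manifold $F$ whose
fundamental group is a normal subgroup of a cocompact lattice of
$\hcr$, with limit set the whole $4$-sphere, such that
$\pi_1F\bs\hcr$ is diffeomorphic to $F\times\RR$. The group $\pi_1F$
is not Gromov hyperbolic and has no Baumslag--Solitar subgroup.
\end{coro}

Our starting point was the work of Parkkonen and Paulin \cite{PP}, who
read the signs of a binary Hamiltonian form on the Ford--Voronoi cells
of $\hcr$, and ask how their lattices compare with reflection
lattices. A horizontal coordinate on a Ford--Voronoi cell is a
quotient of two linear forms, so that its critical points can be read
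on the faces of the cell. We use a function $f$ of this kind on a
compact Coxeter polytope $P$, where two disjoint facets take the place
of the cusp. The main feature of $P$ is that only two of its vertices
lie outside these facets. Extended by reflections, $f$ defines a class
$\xi_1\in H^1(M,\ZZ)$ on a closed manifold $M$ tiled by copies of $P$.
Its critical set consists of disjoint totally geodesic $3$-manifolds
and of isolated points of index $2$ and $3$, which the gradient lines
join into a $12$-regular graph.

We then construct a class $\xi_2$ which fibres each of the
$3$-manifolds, and which tilts the graph so that its vertices can be
cancelled in pairs. The class $N\xi_1+\xi_2$ is fibred for $N$ large.
The class $\xi_2$ comes from a product of two systems of states and
moves in the sense of Jankiewicz, Norin and Wise \cite{JNW}, placed on
the edges of the graph. Perturbing a degenerate class by a second one
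is an idea found in \cite{Ago08} and \cite{Guo}, and the local
cancellation is the one of Morse, as in \cite[\S 5]{Mil}. No step
relies on a computer.

The standard results that we need are collected in Section
\ref{sec:back}. In Section \ref{sec:polytope}, we describe $P$, the
function $f$ and a gradient-like flow. We study the critical graph and
construct $\xi_2$ in Section \ref{sec:graph}, and we obtain the
fibrations in Section \ref{sec:fib}. The commensurability class of the
reflection group of $P$ is identified in Appendix \ref{sec:app}.

\section{Backgrounds}
\label{sec:back}

\subsection{Background on hyperbolic Coxeter polytopes}

Let $\langle\cdot,\cdot\rangle$ be the symmetric bilinear form on
$\RR^6$ with $\langle z,z\rangle=q(z)$, so that
$\hcr=\{z: q(z)=-1,\ z_0>0\}$. Let $(n_k)$ be a finite family of
vectors with $q(n_k)>0$. Let $\ell_k=-\langle\cdot,n_k\rangle$, let
$H_k$ be the hyperplane $\{\ell_k=0\}$ of $\hcr$ and let $s_k$ be the
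reflection in $H_k$. Assume that $P=\bigcap_k\{\ell_k\ge0\}$ has
nonempty interior in $\hcr$, and that for $k\neq l$ the number
$-\langle n_k,n_l\rangle/\sqrt{q(n_k)q(n_l)}$ is either
$\cos\frac{\pi}{m_{kl}}$ for an integer $m_{kl}\ge2$, or is greater
than $1$, in which case $m_{kl}=\infty$. The following facts may be
found in \cite{Vin}.

The group $W$ generated by the $s_k$ is discrete, and is the Coxeter
group with exponents $m_{kl}$. Each of its orbits meets $P$ exactly
once, and the stabiliser $W_z$ of $z\in P$ is generated by the $s_k$
with $z\in H_k$. We call the translates of $P$ {\it chambers}. For a
set of indices $J$, the subgroup $W_J$ generated by $(s_k)_{k\in J}$
is the Coxeter group with the induced exponents. The set
$P_J=P\cap\bigcap_{k\in J}H_k$ is nonempty if and only if $W_J$ is
finite. In this case, $J$ is called {\it spherical} and $P_J$ is a
face of codimension $|J|$. Finally, $P$ is compact if it has a vertex
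and each of its edges has two vertices.

\subsection{Background on fibrations over the circle}

Let $M$ be a closed connected smooth manifold. We say that a class in
$H^1(M,\ZZ)=\operatorname{Hom}(\pi_1M,\ZZ)$ is {\it fibred} if it is
represented by a closed $1$-form without zeros. Integrating this form
gives a submersion $M\to\RR/\ZZ$, which is a smooth fibre bundle by
Ehresmann's theorem.

\begin{lemm}[Schwartzman \cite{Sch}]\label{lem:schw}
Let $Z$ be a smooth vector field on $M$, and let $\omega$ be a closed
$1$-form representing $\xi\in H^1(M,\ZZ)$. If
$\int\omega(Z)\,d\nu>0$ for every probability measure $\nu$ invariant
under the flow $(\varphi_t)$ of $Z$, then $\xi$ is fibred.
\end{lemm}

\begin{proof}
The form $\omega^T=\frac1T\int_0^T\varphi_t^*\omega\,dt$ represents
$\xi$, and $\omega^T(Z)$ is the average of $\omega(Z)$ over orbit
segments of duration $T$. These averages are all positive for $T$
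large, since otherwise a weak limit of the uniform measures on such
segments would contradict the assumption.
\end{proof}

Let $\mathscr C$ be the tiling of $\htr$ by cubes dual to the tiling
by regular right-angled dodecahedra. Its vertex links are icosahedra.

\begin{lemm}[Bestvina--Brady, Stallings]\label{lem:BBS}
Let $\Lambda$ be a group of symmetries of $\mathscr C$ acting freely
and cocompactly, let $\xi:\Lambda\to\ZZ$ be a morphism, and let $h$ be
a map from the vertices of $\mathscr C$ to $\ZZ$ with
$h(\gamma v)=h(v)+\xi(\gamma)$. Assume that

\noindent(1) the increment of $h$ along each edge is nonzero, and
parallel sides of a square have the same increment,

\noindent(2) at each vertex, the edges along which $h$ increases span
a nonempty connected subgraph of the link, and so do those along which
$h$ decreases.

\noindent Then $\xi$ is a fibred class of $\Lambda\bs\htr$.
\end{lemm}

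\begin{proof}
By (1), the map $h$ extends affinely to each cube, as a Morse function
in the sense of \cite{BB}. By (2), it is unbounded, so that
$\xi\neq0$, and its ascending and descending links are connected.
Hence $\ker\xi$ is finitely generated by \cite[Theo.~4.1]{BB}. By
\cite{Sta}, a nonzero class with finitely generated kernel on a closed
hyperbolic $3$-manifold is fibred.
\end{proof}

\section{On the geometry of a compact Coxeter $5$-polytope}
\label{sec:polytope}

From now on, $P$ and $W$ are defined by the eight vectors
\begin{align*}
n_0&=(\tau^2,1,\tau^2,0,\tau,\tau), & n_4&=(1,0,\tau,1,0,0),\\
n_1&=(0,-1,0,0,0,0), & n_5&=(\tau^{-1},0,0,0,\tau,0),\\
n_2&=\tfrac12(0,\tau,-\tau^{-1},1,0,0), & n_6&=(0,0,0,0,-1,1),\\
n_3&=(0,0,0,-1,0,0), & n_7&=(0,0,0,0,0,-1).
\end{align*}
With indices modulo $8$, we have
\begin{equation}\label{eq:gram}
\begin{array}{c|cccccccc}
k&0&1&2&3&4&5&6&7\\ \hline
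q(n_k)&2&1&1&1&2&2&2&1\\
\langle n_k,n_{k+1}\rangle&-1&-\frac\tau2&-\frac12&-1&-1&-\tau&-1&-\tau
\end{array}
\end{equation}
and nonconsecutive vectors are orthogonal. The forms
$\ell_0,\ell_4,\ell_5$ are positive at $(1,0,\dots,0)$, and the five
others vanish there and are linearly independent. Hence $P$ has
nonempty interior. Since $\tau>\sqrt2$, we have $m_{07}=\infty$, and
the rest of the Coxeter diagram is
$$
\nd0\ed4\nd1\ed5\nd2\ed3\nd3\ed4\nd4\ed3\nd5\ed5\nd6\ed4\nd7\;.
$$
It is symmetric under $k\mapsto7-k$. The polytope $P$ is not new: it
is a doubly truncated orthoscheme, and it falls under the
classifications of Im Hof \cite{ImH} and Tumarkin \cite{Tum}. We check
the properties that we need. Let
$$
x_*=P_{\{1,2,4,5,6\}},\quad y_*=P_{\{1,2,3,5,6\}},\quad
E=P_{\{1,2,5,6\}},\quad R_-=P_{\{0,1\}},\quad R_+=P_{\{6,7\}}\;.
$$
Let $\Pi_-=H_0\cap H_1$, $\Pi_+=H_6\cap H_7$ and
$\wS=W(R_-\cup R_+)$.

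\begin{prop}\label{prop:faces}
(1) The polytope $P$ is compact, and its facets $P_0$ and $P_7$ are
disjoint.

\noindent(2) The only vertices of $P$ outside $P_0\cup P_7$ are the
endpoints $x_*$ and $y_*$ of the edge $E$. At each of them, the two
edges not contained in $H_1\cap H_2$ end on $P_0$, and the two edges
not contained in $H_5\cap H_6$ end on $P_7$.

\noindent(3) The set $\wS$ is the locally finite disjoint union of the
translates of $\Pi_-$ and $\Pi_+$. The stabiliser of $\Pi_+$ is
$W_{\{1,2,3,4\}}\times W_{\{6,7\}}$, and the one of $\Pi_-$ is
$W_{\{3,4,5,6\}}\times W_{\{0,1\}}$.
\end{prop}

\begin{proof}
(1) and (2) The maximal connected spherical subdiagrams are $\{0,1\}$,
$\{1,2,3\}$, $\{2,3,4,5\}$, $\{4,5,6\}$ and $\{6,7\}$, with Coxeter
symbols $[4]$, $[5,3]$, $[3,4,3]$, $[3,5]$ and $[4]$. Thus $J$ is
spherical if and only if it contains none of
$$
\{0,7\},\quad\{0,1,2\},\quad\{1,2,3,4\},\quad\{3,4,5,6\},\quad\{5,6,7\}\;.
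$$
In particular, a set containing $0$ is spherical if and only if it
omits $7$, an element of $\{1,2\}$ and an element of $\{3,4,5,6\}$.
So $P_0$ has the faces of the product of a segment and a tetrahedron,
and each of its edges has two vertices. The same holds for $P_7$. The
other edges are the $P_J$ with $J=\{1,\dots,6\}-\{a,b\}$, where $a,b$
are as follows.
$$
\begin{array}{c|c|c}
a&b&\text{vertices of }P_J\\ \hline
3&4&x_*\text{ and }y_*\\
1\text{ or }2&3\text{ or }4&P_{J\cup\{0\}}\text{ and }P_{J\cup\{a\}}\in\{x_*,y_*\}\\
5\text{ or }6&3\text{ or }4&P_{J\cup\{7\}}\text{ and }P_{J\cup\{a\}}\in\{x_*,y_*\}\\
1\text{ or }2&5\text{ or }6&P_{J\cup\{0\}}\text{ and }P_{J\cup\{7\}}
\end{array}
$$
Both assertions follow.

(3) The face $R_+$ is bounded in $\Pi_+$ by $H_1,\dots,H_4$, and
$n_1,\dots,n_4$ are orthogonal to $n_6$ and $n_7$. Hence $R_+$ is the
Coxeter tetrahedron $[5,3,4]$, and its images under $W_{\{1,2,3,4\}}$
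tile $\Pi_+$. The stabilisers of the points of $R_+$ lie in
$W_{\{1,2,3,4\}}\times W_{\{6,7\}}$. Since each orbit meets $P$ only
once, any $g\in W$ such that $g\Pi_+$ meets $\Pi_+$ belongs to this
group. The case of $\Pi_-$ is symmetric, and no translate of $\Pi_-$
meets $\Pi_+$ since $R_-\cap R_+=\emptyset$.
\end{proof}

All the finite exponents $m_{0k}$ and $m_{7k}$ are even. There is
hence a morphism $\rho:W\to\operatorname{Isom}(\RR)$ which sends $s_0$
and $s_7$ to the reflections in $0$ and $1$ respectively, and
$s_1,\dots,s_6$ to the identity. Let $\epsilon(g)=\pm1$ be the linear
part of $\rho(g)$. We define
$$
f=\frac{\ell_0}{\ell_0+\ell_7}:P\to[0,1]\;,
$$
and we extend $f$ to a continuous map $\hcr\to\RR$ by
$f(gz)=\rho(g)f(z)$. It is smooth on each chamber, and on a given
chamber we denote by $df$ the differential of this restriction.

Since $f$ is a quotient of linear forms on $P$, its differential along
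a face vanishes nowhere, unless $f$ is constant on this face. The
points of $E$ are the positive multiples in $\hcr$ of the vectors
$(\tau,0,\tau t,t,1,1)$, from $y_*$ at $t=0$ to $x_*$ at
$t=\tau/\sqrt5$. On these vectors, $\ell_7=1$ and
$\ell_0=\tau+2-\tau^3t$. Therefore
\begin{equation}\label{eq:levels}
0<f(x_*)<f(y_*)<1\;.
\end{equation}
By Proposition \ref{prop:faces} (2), the map $f$ is hence nonconstant
on every face of positive dimension not contained in $P_0\cup P_7$. We
call $C=\wS\cup Wx_*\cup Wy_*$ the {\it critical set}.

Let $p_-$ and $p_+$ be the orthogonal projections of $\RR^6$ to the
planes $\RR n_1+\RR n_2$ and $\RR n_5+\RR n_6$. Let $u$ be the linear
form which vanishes on these planes and on $x_*$, with $u(y_*)=1$.
Then $(u,p_-,p_+)$ is a system of coordinates on $\hcr$, in which
$E=[0,1]\times\{0\}\times\{0\}$.

\begin{prop}\label{prop:field}
There exists a smooth vector field $Z$ on $\hcr$, vanishing on $C$,
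with $g_*Z=\epsilon(g)Z$ for all $g\in W$, such that

\noindent(1) $df(Z)>0$ on $Q-C$, for every chamber $Q$,

\noindent(2) for some $c>0$, we have $df(Z)\ge c\;d(\cdot,\Pi_\pm)$ on
a neighbourhood of $R_\pm$ in $P$,

\noindent(3) on a neighbourhood of $E$, the flow of $Z$ is given by
\begin{equation}\label{eq:normal}
\dot u=\theta(u,p_-,p_+),\qquad \dot p_-=-p_-,\qquad \dot p_+=p_+\;,
\end{equation}
where $\theta(u,0,0)$ has the same sign ($+$, $0$ or $-$) as $u(1-u)$.
\end{prop}

\begin{proof}
For every $z\in P$, we define a field $Z_z$ on a small ball $B_z$
centred at $z$, with $g_*Z_z=\epsilon(g)Z_z$ for $g\in W_z$, and with
$df(Z_z)>0$ on $(B_z\cap P)-C$.

Let $z=x_*$. We use as a chart the orthogonal projection to
$$
x_*^\perp=(\RR n_1+\RR n_2)\oplus(\RR n_4+\RR n_5+\RR n_6)\;,
$$
in which $W_z$ acts linearly, preserving both summands, and $P$ is a
simplicial cone near $0$. Let $Z_z$ be the linear field
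$(-\mathrm{id})\oplus\mathrm{id}$. The first summand contains the two
edges leading to $P_0$, and the second one contains the three edges
leading to $y_*$ or to $P_7$. By Equation \eqref{eq:levels}, the
linear form $w\mapsto df_{x_*}(Z_z(w))$ is positive on these five
edges, hence is at least a positive multiple of $|w|$ on the cone. It
differs from $df_w(Z_z(w))$ by $\operatorname{O}(|w|^2)$, so that
$Z_z$ is as required. If $z=y_*$, we use in the same way the field
$(-\mathrm{id})\oplus\mathrm{id}$ on
$y_*^\perp=(\RR n_1+\RR n_2+\RR n_3)\oplus(\RR n_5+\RR n_6)$. If $z$
is an interior point of $E$, we use Equation \eqref{eq:normal} with
$\theta=1$. In these three cases, $Z_z$ has near $z$ the form stated
in (3).

Let $z\in R_-$. Let $\ell'_0=\ell_0\circ s_1=\ell_0+2\ell_1$, and
$Z_z=\operatorname{grad}(\ell_0\ell'_0)$. As $s_1n_0$ is orthogonal to
$n_0$, the function $\ell_0\ell_0'$ changes sign under $s_0$. It is
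invariant under $s_1,s_3,\dots,s_6$, which gives the equivariance. On
$P$, we have $0\le\ell_0\le\ell'_0$. Hence near $R_-$ in $P$, both
$|Z_z|$ and $d(\cdot,\Pi_-)$ are comparable to $\ell'_0$, and
$$
df(Z_z)=\ell'_0\,\Big(\frac{2}{\ell_0+\ell_7}+\operatorname{O}(\ell'_0)\Big)\;.
$$
This gives the estimate in (2). If $z\in P_0-R_-$, we take
$Z_z=\operatorname{grad}\ell_0$. Symmetrically, we take
$-\operatorname{grad}\big(\ell_7\,(\ell_7\circ s_6)\big)$ if
$z\in R_+$, and $-\operatorname{grad}\ell_7$ if $z\in P_7-R_+$.

Any other $z$ is interior to a face on which $f$ is nonconstant. The
group $W_z$ fixes this face pointwise and lies in $\ker\epsilon$. We
take a vector at $z$ tangent to the face on which $df$ is positive,
and we extend it by parallel transport along the rays from $z$.

Let us choose $B_z$ so small that its closure meets only those faces
of chambers which contain $z$, and that $gB_z\cap B_z=\emptyset$ for
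$g\notin W_z$. Then $Z_z$ extends equivariantly to $WB_z$. We cover
$P$ by finitely many balls $B_z$, and we glue the fields with a smooth
$W$-invariant partition of unity. Near any of the faces $x_*$, $y_*$,
$E$, $R_\pm$, only the fields $Z_z$ with $z$ in that face contribute.
The required properties are preserved by convex combinations, and (1)
passes from $P$ to the other chambers by equivariance.
\end{proof}

We fix such a field $Z$. It is complete, since $W$ is cocompact.

\begin{lemm}\label{lem:orbits}
(1) The map $f$ is strictly increasing along the nonconstant orbits of
$Z$.

\noindent(2) An orbit segment disjoint from $f^{-1}(\ZZ)$ is contained
in a chamber.

\noindent(3) A nonconstant complete orbit contained in $P$, on which
$f$ stays in a compact subset of $]0,1[$\,, is contained in $E$.
\end{lemm}

\begin{proof}
Assertion (1) follows from Proposition \ref{prop:field} (1). For
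$1\le k\le6$, the flow commutes with $s_k$, hence preserves $H_k$ and
each of its sides. An orbit can therefore leave $P$ only through
$P_0\cup P_7$, which gives (2). By (1), an orbit as in (3) tends to
$x_*$ in the past and to $y_*$ in the future. By Equation
\eqref{eq:normal}, it meets both $\{p_-=0\}=H_1\cap H_2$ and
$\{p_+=0\}=H_5\cap H_6$. These two sets are invariant, so that the
orbit lies in $E$.
\end{proof}

\section{The critical graph of $W$}
\label{sec:graph}

The {\it critical graph} of $W$ is $\X=WE$. Let $G=W_{\{1,\dots,6\}}$.
We first study the subgraph $X=GE$. It is bipartite, with {\it
$x$-vertices} $gx_*$ and {\it $y$-vertices} $gy_*$ for $g\in G$. Since
$s_4$ fixes $x_*$ and $s_3$ fixes $y_*$, the images of $E$ under the
dihedral group $W_{\{3,4\}}$ form a cycle of length $8$. We call its
translates by $G$ {\it octagons}.

\begin{lemm}\label{lem:oct}
The graph $X$ is connected, and the octagons generate its first
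homology group.
\end{lemm}

\begin{proof}
Every pair in $\{1,\dots,6\}$ other than $\{3,4\}$ is contained in
$\{1,2,4,5,6\}$ or in $\{1,2,3,5,6\}$. By the Coxeter presentation,
$G$ is hence the quotient of the amalgam
$W_{x_*}*_{W_{\{1,2,5,6\}}}W_{y_*}$ by the normal closure $L$ of
$(s_3s_4)^4$, and $X$ is the quotient by $L$ of its Bass--Serre tree.
As $W_{x_*}$ and $W_{y_*}$ inject in $G$, the group $L$ acts freely on
this tree, and $\pi_1X=L$. The axes of the conjugates of $(s_3s_4)^4$
project to the octagons.
\end{proof}

Let $I$ be the set of vertices of a regular icosahedron. Let
$\sigma_1,\sigma_2,\sigma_3$ be Coxeter generators of its symmetry
group $[5,3]$, so that $\sigma_1$ and $\sigma_2$ generate the
stabiliser of a vertex $i_*$, and $\sigma_3i_*$ is adjacent to $i_*$.
Since $m_{34}$ is even, there are morphisms $\alpha,\beta:G\to[5,3]$
with
$$
\alpha(s_k)=\beta(s_{7-k})=\sigma_k\quad\text{and}\quad
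\alpha(s_{7-k})=\beta(s_k)=1\qquad\text{for }k=1,2,3\;.
$$
We give $gx_*$ the {\it colour} $\alpha(g)i_*\in I$, and $gy_*$ the
colour $\beta(g)i_*\in I$. An edge has {\it type} $(i,j)$ if its
$x$-vertex has colour $i$ and its $y$-vertex has colour $j$. The two
following properties are read at $x_*$, at $y_*$ and on
$W_{\{3,4\}}E$, and hold everywhere by equivariance.
\begin{itemize}
\item[(A)] Every vertex of $X$ has twelve neighbours, one of each
colour.
\item[(B)] The successive edges of an octagon have types
$(i,j),(i,j'),(i',j'),(i',j)$, followed by the same four types again,
where $i'$ is adjacent to $i$ and $j'$ is adjacent to $j$.
\end{itemize}

We identify $I$ with $\ZZ/3\ZZ\times\{\pm1\}\times\{\pm1\}$, the
triple $(k,a,b)$ being the point $a\,w_k+b\,\tau\,w_{k+1}$ for an
orthonormal basis $(w_k)_{k\in\ZZ/3\ZZ}$ of $\RR^3$. The five vertices
adjacent to $(k,a,b)$ are
\begin{equation}\label{eq:ico}
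(k,-a,b),\qquad(k+1,b,\pm1),\qquad(k-1,\pm1,a)\;.
\end{equation}
The six {\it pairs} $I_{k,a}=\{(k,a,1),(k,a,-1)\}$ partition $I$. We
number them from $1$ to $6$, and denote by $\mu(i)$ the number of the
pair containing $i$. Adjacent vertices lie in different pairs. The
{\it move} at $(k,a,b)$ is the set
$$
m(k,a,b)=I_{k,a}\cup I_{k+1,-b}\;.
$$
By Equation \eqref{eq:ico}, we have the following property.
\begin{itemize}
\item[(C)] The set $m(i)$ contains $i$ and contains no vertex adjacent
to $i$.
\end{itemize}
A map $\psi:I\to\{\pm1\}$ is {\it admissible} if it takes both values
on each pair and if $\prod_{k,a}\psi(k,a,1)=1$. For instance,
$\psi_*(k,a,b)=b$ is admissible. Changing the sign of an admissible
map on an even number of pairs, in particular on a move or on the
whole of $I$, gives an admissible map.

\begin{lemm}\label{lem:adm}
If $\psi$ is admissible, then each of $\psi^{-1}(1)$ and
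$\psi^{-1}(-1)$ spans a nonempty connected subgraph of the
icosahedron.
\end{lemm}

\begin{proof}
As $-\psi$ is admissible, we only consider $\psi^{-1}(1)$. Let
$b_{k,a}=\psi(k,a,1)$. The elements of $\psi^{-1}(1)$ are the six
vertices $i_{k,a}=(k,a,b_{k,a})$, and $i_{k,a}$ is adjacent to
$i_{k+1,\,b_{k,a}}$ by Equation \eqref{eq:ico}. The product of the
three signs $b_{k,1}b_{k,-1}$ is $1$, so that $b_{k,1}=b_{k,-1}$ for
some $k$. For this $k$, the vertices $i_{k,1}$ and $i_{k,-1}$ have a
common neighbour in $\psi^{-1}(1)$, and every element of
$\psi^{-1}(1)$ is joined to one of them in at most two steps.
\end{proof}

We attach to each vertex $v$ of $X$ a matrix
$S_v:I\times I\to\{\pm1\}$ as follows. Let
$S_{y_*}(i,j)=\psi_*(i)\psi_*(j)$. If $v$ and $v'$ are joined by an
edge of type $(i,j)$, then $S_{v'}$ is obtained from $S_v$ by changing
the signs of the entries in $m(i)\times m(j)$. This is consistent by
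Lemma \ref{lem:oct}, since the types in an octagon occur twice each.
Crossing an edge either leaves a given row or column unchanged, or
changes its sign on a move. Hence {\it all the rows and columns of
every $S_v$ are admissible}.

\begin{lemm}\label{lem:height}
There exists a map $h$ from the vertices of $X$ to $\ZZ$ such that
\begin{equation}\label{eq:h}
h(v')-h(v)=\mu(i)\,\mu(j)\,S_v(i,j)
\end{equation}
whenever $v$ and $v'$ are joined by an edge of type $(i,j)$. When
going around an octagon, the increments of $h$ on two opposite edges
are opposite.
\end{lemm}

\begin{proof}
By (C), we have $S_{v'}(i,j)=-S_v(i,j)$, so that the right hand side
of Equation \eqref{eq:h} defines a $1$-cochain on $X$. Consider four
consecutive edges of an octagon, the first one having type $(i,j)$. By
(B) and (C), the entry $(i,j)$ of the matrix changes along the first
edge and along none of the three others. The fifth edge has again type
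$(i,j)$, hence carries the value opposite to the one of the first. The
cochain thus vanishes on the octagons, and is a coboundary by Lemma
\ref{lem:oct}.
\end{proof}

An element $g$ of $\ker\alpha\cap\ker\beta$ preserves the types. The
entrywise quotient $S_{gv}/S_v$ is hence independent of $v$, and
defines a morphism from $\ker\alpha\cap\ker\beta$ to a finite group.
Its kernel $G'$ has finite index in $G$. For $g\in G'$, the integer
$\chi(g)=h(gv)-h(v)$ is independent of $v$ by Equation \eqref{eq:h},
and $\chi:G'\to\ZZ$ is a morphism.

Let $r:W\to G$ be the retraction sending $s_0$ and $s_7$ to $1$, which
exists for the same reason as $\rho$. We define a finite index
subgroup of $W$ and two morphisms from it to $\ZZ$ by
$$
W'=\ker\epsilon\cap r^{-1}(G'),\qquad \xi_1(g)=\rho(g)(0),\qquad
\xi_2(g)=\chi(r(g))\;.
$$
The stabilisers in $W$ of the points of $E$ lie in $G$. Hence
$gz\mapsto r(g)z$, for $g\in W$ and $z\in E$, is a well defined
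covering of graphs $\X\to X$. We use it to pull back the colours and
the map $h$ to $\X$, and we write $\mu(v)=\mu(i)$ if the vertex $v$
has colour $i$. For $g\in W'$, we have
$$
f\circ g=f+\xi_1(g),\qquad h\circ g=h+\xi_2(g),\qquad\mu\circ g=\mu\;.
$$

For every edge $e$ of $\X$, let $e_-$ and $e_+$ be its endpoints, with
$f(e_-)<f(e_+)$, and let $h(e)=h(e_-)+h(e_+)$. The stabiliser of a
vertex preserves $f$ and is transitive on its edges. A vertex is thus
either the lower endpoint of all its edges, or the upper endpoint of
all of them. Consider the $W'$-invariant set of edges
$$
\M=\{e\;:\;\mu(e_-)=\mu(e_+)\ \text{ and }\ h(e_-)>h(e_+)\}\;.
$$
For distinct $e,e'\in\M$, we write $e\to e'$ if $e_-$ and $e'_+$ are
joined by an edge of $\X$.

\begin{prop}\label{prop:match}
Every vertex of $\X$ lies on exactly one edge in $\M$. If $e\to e'$,
then $h(e')\ge h(e)+1$.
\end{prop}

\begin{proof}
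By (A), a vertex $v$ has exactly two neighbours $v'$ with
$\mu(v')=\mu(v)$, and their colours form a pair. Since the rows and
columns of the matrices are admissible, Equation \eqref{eq:h} gives
$h(v')-h(v)=\mu(v)^2$ for one of them and $-\mu(v)^2$ for the other
one. The first claim follows.

Let $e\to e'$, $a=\mu(e_-)$ and $b=\mu(e'_+)$. Then
$h(e)=2h(e_-)-a^2$, $h(e')=2h(e'_+)+b^2$ and
$h(e'_+)-h(e_-)=\pm ab$. Therefore
$$
h(e')-h(e)=(a\pm b)^2\;.
$$
This integer vanishes only if $a=b$ and $h(e_-)>h(e'_+)$. The edge
between $e_-$ and $e'_+$ would then belong to $\M$, hence be equal to
both $e$ and $e'$, a contradiction.
\end{proof}

\begin{prop}\label{prop:three}
Let $\Ga$ be a torsion-free subgroup of finite index in $W'$. Then
$\Sigma=\Ga\bs\wS$ is a closed totally geodesic $3$-submanifold of
$\Ga\bs\hcr$, and the restriction of $\xi_2$ to each component of
$\Sigma$ is fibred.
\end{prop}

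\begin{proof}
The first claim follows from Proposition \ref{prop:faces} (3).
Consider a component $\Lambda\bs g\Pi_+$, where $g\in W$ and $\Lambda$
is the stabiliser of $g\Pi_+$ in $\Ga$. Let $D=W_{\{1,2,3,4\}}$. The
set $W_{\{1,2,3\}}R_+$ is a regular right-angled dodecahedron, whose
images under $gD$ tile $g\Pi_+$. Let $\mathscr C$ be the dual tiling.
Its vertices are indexed by $D/W_{\{1,2,3\}}$ and its edges by
$D/W_{\{1,2,4\}}$. Sending the vertex and the edge indexed by $d\in D$
to $gdy_*$ and $gdx_*$ identifies the subdivided $1$-skeleton of
$\mathscr C$ with the subgraph $gDE$ of $\X$. This gives a map $h$ on
the vertices of $\mathscr C$, which we compute on the image $r(g)DE$
of this subgraph in $X$. There, the boundaries of the squares become
octagons.

An element $\gamma\in\Lambda$ can be written $gd'wg^{-1}$ with
$d'\in D$ and $w\in W_{\{6,7\}}$, and it sends the vertex of
$\mathscr C$ indexed by $d$ to the one indexed by $d'd$. The element
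$r(w)\in\{1,s_6\}$ commutes with $D$ and fixes $y_*$. Hence
$r(g)d'dy_*=r(\gamma)r(g)dy_*$, and $h\circ\gamma=h+\xi_2(\gamma)$ on
the vertices of $\mathscr C$.

Let us check the assumptions of Lemma \ref{lem:BBS}. Parallel sides of
a square have the same increment by Lemma \ref{lem:height}. Let $y$ be
a vertex of $\mathscr C$, with colour $j$. The colours of its
neighbouring $x$-vertices identify its link with the icosahedron. Let
$x_i$ be the one with colour $i$, and let $y_i$ be the other endpoint
of the edge of $\mathscr C$ through $x_i$. Since
$\beta(D)=\{1,\sigma_3\}$, all the $y_i$ have the same colour $j'$,
which is adjacent to $j$. By (C), we have $S_{x_i}(i,j')=S_y(i,j')$.
Thus
$$
h(y_i)-h(y)=\mu(i)\,\big(\mu(j)\,S_y(i,j)+\mu(j')\,S_y(i,j')\big)\;.
$$
As $\mu(j)\neq\mu(j')$, this is nonzero, and its sign as a function of
$i$ is one of the columns $S_y(\cdot,j)$ and $S_y(\cdot,j')$. This
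column is admissible, and Lemmas \ref{lem:adm} and \ref{lem:BBS}
conclude.

For the translates of $\Pi_-$, we exchange $k$ with $7-k$, the
$x$-vertices with the $y$-vertices, and the columns with the rows.
\end{proof}

\section{Fibrations}
\label{sec:fib}

By Selberg's lemma, every finite index subgroup of $W$ contains a
torsion-free orientation preserving subgroup of finite index in $W'$.
With Proposition \ref{prop:arith}, the next result hence gives Theorem
\ref{theo:intro}.

\begin{theo}\label{theo:main}
Let $\Ga$ be a torsion-free subgroup of finite index in $W'$. For
every large enough integer $N$, the class $N\xi_1+\xi_2$ of the closed
hyperbolic $5$-manifold $M=\Ga\bs\hcr$ is fibred.
\end{theo}

\noindent{\bf Proof.} We reverse the flow of $Z$ along the edges in
$\M$, we set $\Sigma$ in motion, and we apply Lemma \ref{lem:schw} to
the resulting flow.

Fix $\eta>0$ with $\eta<f(x_*)$ and $f(y_*)<1-\eta$, and let
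$$
K=f^{-1}\big(\ZZ+[\eta,1-\eta]\big)\;.
$$
This closed $W$-invariant set is disjoint from $\wS$. For $e\in\M$,
let $B_e$ be the closed $\delta_0$-neighbourhood of $e$. We fix
$\delta_0>0$ so small that the $B_e$ are pairwise disjoint, that
$f(B_e)\subset\ZZ+\,]\eta,1-\eta[$\,, and that $Z$ has the form stated
in Proposition \ref{prop:field} (3) on each $B_e$. For $e=gE$, the
coordinates are the ones transported by $g$, except that we exchange
$p_-$ with $p_+$ and replace $u$ by $1-u$ when $\epsilon(g)=-1$. For
$0<\delta<\delta_0$, let $U_e$ be the closed $\delta$-neighbourhood of
$e$.

\medskip\noindent
{\bf Claim 1.} If $\delta$ is small enough, the following holds for
all $e,e'\in\M$. If an orbit segment of $Z$ contained in $K$ starts in
$U_e$, meets $\partial B_e$ and ends in $U_{e'}$, then $e\to e'$.

\begin{proof}
By Lemma \ref{lem:orbits} (2), the segment lies in a chamber $Q$. The
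intersection $Q\cap\X$ is a single edge $E_Q$, so that $Q\cap e$ is
empty, or an endpoint of $E_Q$, or $E_Q$ itself. As $\delta\to0$, the
compact set $Q\cap U_e$ decreases to $Q\cap e$. This is uniform in
$(Q,e)$, since up to $\Ga$ there are only finitely many such pairs
with $Q\cap B_e\neq\emptyset$. For $\delta$ small, both $e$ and $e'$
thus meet $Q$, and the segment starts close to $Q\cap e$ and ends
close to $Q\cap e'$.

If $e\neq e'$, these edges are disjoint, hence they meet $Q$ in the
two different endpoints of $E_Q$. Since $f$ increases along the
segment, for $\delta$ small the lower endpoint is the one on $e$.
Hence $E_Q$ joins $e_-$ to $e'_+$, and $e\to e'$.

Assume for a contradiction that there are such segments with $e=e'$
for a sequence of values of $\delta$ tending to $0$. We may assume
that $Q$ and $e$ are fixed, and that the segments contain points
$z_n\in\partial B_e$ converging to a point $z$. The edge $e$ is
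invariant under the flow and $z\notin e$. The times between $z_n$ and
the two ends of its segment hence tend to infinity. Thus the complete
orbit of $z$ lies in $Q$, and $f$ maps it into $f(Q\cap e)$. This
orbit is nonconstant, as the only zeros of $Z$ in $B_e$ are $e_\pm$.
By Lemma \ref{lem:orbits} (1), the set $Q\cap e$ is not a point, so
that $e=E_Q$. Lemma \ref{lem:orbits} (3) then gives $z\in e$, a
contradiction.
\end{proof}

We fix such a $\delta$. For $e\in\M$, let $b_e\ge0$ be a smooth
function with support in $U_e$, with $b_e>\theta$ on $e$. Let
$Y_1$ be the vector field equal to $-b_e\,\partial/\partial u$ on each
$B_e$, and to $0$ elsewhere. Since $\Ga$ acts freely on $\M$, we may
make these choices so that $Y_1$ is $\Ga$-invariant.

By Proposition \ref{prop:three}, the restriction of $\xi_2$ to
$\Sigma$ is represented by a closed $1$-form $\omega_\Sigma$ without
zeros. Choose a vector field on $\Sigma$ on which $\omega_\Sigma$ is
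positive. Lift and extend it to a smooth $\Ga$-invariant field $Y_2$
on $\hcr$, supported in a neighbourhood of $\wS$ which is disjoint
from $K$ and in which the estimate of Proposition \ref{prop:field} (2)
holds in every chamber. In each chamber, $df(Y_2)$ vanishes along
$\wS$, so that $|df(Y_2)|\le c'\,d(\cdot,\wS)$ for a uniform constant
$c'>0$. We fix $\kappa\in\;]0,c/c'[$ and we define
$$
Z'=Z+Y_1+\kappa\,Y_2\;.
$$
This field is $\Ga$-invariant, and we denote by $(\varphi_t)$ its
flow, both on $\hcr$ and on $M$. It is equal to $\kappa Y_2$ on $\wS$.
Outside $\wS\cup\bigcup_{e\in\M}U_e$, we have $df(Z')>0$ in every
chamber.

Let $\omega_1$ and $\omega_2$ be closed $1$-forms on $M$ representing
$\xi_1$ and $\xi_2$. For every $(\varphi_t)$-invariant probability
measure $\nu$ on $M$ and for $k=1,2$, let
$A_k(\nu)=\int\omega_k(Z')\,d\nu$.

\medskip\noindent
{\bf Claim 2.} We have $A_1(\nu)\ge0$. If $A_1(\nu)=0$, then the
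support of $\nu$ is contained in $\Sigma\cup(\Ga\bs K)$.

\begin{proof}
Let $\lambda:\RR\to\RR$ be continuous, strictly increasing on
$[-\eta,\eta]$ and constant on $[\eta,1-\eta]$, with
$\lambda(t+1)=\lambda(t)+1$. Let $\widehat f=\lambda\circ f$. This map
is locally constant near each $U_e$, and $f$ is nondecreasing along
the flow outside the $U_e$. Hence
$\widehat f\circ\varphi_1-\widehat f\ge0$, with strict inequality
outside $\wS\cup K$. Since $\widehat f$ differs from a primitive of
$\omega_1$ by a $\Ga$-invariant continuous function, the invariance of
$\nu$ gives
$A_1(\nu)=\int_M(\widehat f\circ\varphi_1-\widehat f\,)\,d\nu$.
\end{proof}

\noindent
{\bf Claim 3.} If the support of $\nu$ is contained in $\Sigma$ or in
$\Ga\bs K$, then $A_2(\nu)>0$.

\begin{proof}
On $\Sigma$, the form $\omega_2-\omega_\Sigma$ is exact. In the first
case, we hence have
$A_2(\nu)=\kappa\int\omega_\Sigma(Y_2)\,d\nu>0$.

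For the second case, note first that no complete orbit of $Z'$ is
contained in some $B_e$. Indeed, the equations $\dot p_\pm=\pm p_\pm$
would force it to lie on the compact segment $B_e\cap\{p_-=p_+=0\}$,
on which $\dot u=\theta-b_e$ is negative. By compactness, the orbit
segments contained in the sets $B_e$ have uniformly bounded durations.
The same holds for the orbit segments contained in
$K-\bigcup_eU_e$, since along them $f$ stays in an interval of length
less than $1$, and increases with speed bounded from below.

Now let $(z_t)$ be an orbit of $Z'$ contained in $K$. It meets some
$U_{e_0}$ at a time $t_0\ge0$. Given $t_n$ and $e_n$ with
$z_{t_n}\in U_{e_n}$, let $t'_n$ be the first time after $t_n$ at
which the orbit is in $\partial B_{e_n}$. Let $t_{n+1}$ be the first
time after $t'_n$ at which it is in one of the sets $U_e$, say
$U_{e_{n+1}}$. By the above, $t_{n+1}-t_n\le T$ for a constant $T$.
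From its last passage in $U_{e_n}$ before $t'_n$ until $t_{n+1}$, the
orbit follows the field $Z$. Hence $e_n\to e_{n+1}$ by Claim 1, and
$h(e_n)\ge h(e_0)+n$ by Proposition \ref{prop:match}.

Let $\widehat h$ be a primitive of $\omega_2$ on $\hcr$. By
equivariance, $2\,\widehat h-h(e)$ is bounded on $U_e$, uniformly in
$e\in\M$. As $\widehat h$ is Lipschitz along the flow, we obtain
$$
\liminf_{t\to+\infty}\;\frac{\widehat h(z_t)-\widehat h(z_0)}{t}
\ge\frac1{2T}\;.
$$
This applies to the lifts of all the orbits in the support of $\nu$,
and Birkhoff's ergodic theorem gives $A_2(\nu)\ge\frac1{2T}$.
\end{proof}

If $A_1(\nu)=0$, then by Claim 2 the measure $\nu$ is a convex
combination of invariant measures supported in the disjoint compact
sets $\Sigma$ and $\Ga\bs K$, so that $A_2(\nu)>0$ by Claim 3. The
maps $A_1$ and $A_2$ are continuous on the compact space of invariant
probability measures. Hence $A_1$ is bounded from below by a positive
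constant on the compact set $\{A_2\le0\}$. Since $A_1\ge0$ and $A_2$
is bounded, we have $NA_1+A_2>0$ everywhere for $N$ large enough.
Theorem \ref{theo:main} now follows from Lemma \ref{lem:schw}.
\hfill$\Box$

\begin{proof}[Proof of Corollary \ref{coro:intro}]
Dividing a fibred class of $M$ by an integer, we may assume that it is
onto $\ZZ$. The fibre $F$ is then connected, $\pi_1F$ is the kernel of
the class, and $\pi_1F\bs\hcr$ is diffeomorphic to $F\times\RR$. In
particular, $F$ is aspherical. As an infinite normal subgroup of the
cocompact lattice $\Ga$, the group $\pi_1F$ has full limit set, has
trivial centraliser in $\Ga$, and contains no Baumslag--Solitar group.

The last step is the argument of \cite{IMM}. Since the centraliser is
trivial, $\Ga/\pi_1F\simeq\ZZ$ embeds in
$\operatorname{Out}(\pi_1F)$. By theorems of Paulin and Rips (see
\cite{Pau} and \cite[Cor.~1.3]{BF}), a torsion-free hyperbolic group
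with infinite outer automorphism group splits nontrivially over a
trivial or infinite cyclic subgroup. In such a splitting of $\pi_1F$,
the vertex groups would have infinite index, hence be groups of
noncompact aspherical $4$-manifolds. The Mayer--Vietoris sequence
would give $H_4(F,\ZZ/2\ZZ)=0$, which is absurd.
\end{proof}

\appendix
\section{An arithmetic description of the reflection group}
\label{sec:app}

This appendix only uses the compactness of $P$ and Equation
\eqref{eq:gram}.

\begin{prop}\label{prop:arith}
The group $W$ is commensurable with $\operatorname{O}^+(q,\ZZ[\tau])$.
\end{prop}

\begin{proof}
The vectors $n_0,\dots,n_7$ span $\QQ(\tau)^6$, hence generate a
$\ZZ[\tau]$-lattice $\mathscr L$ commensurable with $\ZZ[\tau]^6$. By
Equation \eqref{eq:gram}, all the numbers
$2\langle n_k,n_l\rangle/q(n_k)$ belong to $\ZZ[\tau]$. Therefore $W$
is contained in the stabiliser of $\mathscr L$ in the isometry group
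of $\hcr$. This stabiliser is commensurable with
$\operatorname{O}^+(q,\ZZ[\tau])$, and it is discrete since the Galois
conjugate of $q$ is positive definite. Being cocompact, $W$ has finite
index in it.
\end{proof}

\end{document}
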